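\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\nul}{nullity}

\title[Morse indices and sharp Morse inequalities]{Morse indices of simple closed geodesics on $2$-spheres and sharp Morse inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all sequences of integers which count, by Morse index, the simple closed geodesics of a bumpy $2$-sphere. They are characterized by the strong Morse inequalities of $\R P^N$, where $N\ge3$ is the largest odd index that occurs. We also prove that a bumpy $2$-sphere with infinitely many simple closed geodesics has infinitely many of each index $2$, $3$ and $4$, and that no other index has this property.
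\end{abstract}
\maketitle

\section{Introduction}

Our starting point is the theorem of Lusternik and Schnirelmann \cite{LS}, whose proof was completed by Ballmann \cite{Ba} and Grayson \cite{Gr}.

\begin{thm}
Every Riemannian $2$-sphere carries three simple closed geodesics.
\end{thm}

A metric is \emph{bumpy} if none of its closed geodesics has a nonzero periodic normal Jacobi field. Such metrics are $C^\infty$-generic \cite{Ab,Ano}. Ko \cite{Ko} proved that a bumpy $2$-sphere has simple closed geodesics $\gamma_1,\gamma_2,\gamma_3$ with $\ind(\gamma_k)=k$ and $|\gamma_1|<|\gamma_2|<|\gamma_3|$. This can also be derived from the work of De Philippis, Marini, Mazzucchelli and Suhr \cite{DMMS}. For minimal hypersurfaces, the corresponding index theory is due to Marques and Neves \cite{MN} and Zhou \cite{Z}, and the Morse inequalities to Marques, Montezuma and Neves \cite{MMN}.

Let the \emph{type number} $c_k(g)\in\{0,1,\dots,\infty\}$ be the number of unoriented simple closed geodesics of index $k$ on $(S^2,g)$. Point curves are not counted. Put $M_g(t)=\sum_kc_k(g)t^k$. Ko also established strong Morse inequalities. For a bumpy sphere with finitely many simple closed geodesics they amount to
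\begin{equation}\label{old}
M_g(t)=t+t^2+t^3+(1+t)Q(t),
\end{equation}
where $Q$ has nonnegative coefficients. This leaves the question of which type numbers actually occur. We show that \eqref{old} is not sufficient, and we find the exact condition.

\begin{thm}\label{main}
Let $(c_k)_{k\ge0}$ be any sequence of nonnegative integers. There is a bumpy metric $g$ on $S^2$ with $c_k(g)=c_k$ for all $k$ if and only if
\begin{equation}\label{new}
\sum_{k\ge0}c_kt^k=t+t^2+\dots+t^N+(1+t)Q(t)
\end{equation}
for an odd integer $N\ge3$ and a polynomial $Q$ of degree at most $N$ with nonnegative integer coefficients. In that case $g$ can be chosen arbitrarily $C^1$-close to the round metric. The type numbers of bumpy metrics of positive curvature are exactly the sequences \eqref{new} with $Q(0)=0$.
\end{thm}

\begin{rmk}
Here $N$ is the largest odd index, and \eqref{new} is the Morse relation of $\R P^N$ relative to a point. In particular the positive indices have no gaps. The condition is stronger than that: $t+t^2+2t^3+t^4+t^5+t^6$ has no gaps and satisfies \eqref{old}, but it does not occur. That $c_k=0$ for large $k$ is part of the conclusion.
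\end{rmk}

The lengths and intersections of the geodesics of lower index can also be controlled.

\begin{thm}\label{chain}
Let $\gamma$ be a simple closed geodesic of index $n$ on a bumpy $2$-sphere. For each $1\le k<n$ there is a simple closed geodesic $\beta$ with
\[
\ind(\beta)=k,\qquad |\beta|<|\gamma|,\qquad \#(\beta\cap\gamma)=2\lceil k/2\rceil .
\]
Consequently there are simple closed geodesics $\gamma_1,\dots,\gamma_n=\gamma$ with $\ind(\gamma_k)=k$ and $|\gamma_1|<\dots<|\gamma_n|$.
\end{thm}

Since index $3$ always occurs, Ko's theorem is the case $n=3$. For general metrics we obtain the following.

\begin{cor}\label{general}
Let $\gamma$ be a simple closed geodesic of index $n$ on any Riemannian $2$-sphere. For each $1\le k<n$ there is a simple closed geodesic $\beta$ with $|\beta|\le|\gamma|$, $\#(\beta\cap\gamma)=2\lceil k/2\rceil$ and $\ind(\beta)\le k\le\ind(\beta)+\nul(\beta)$.
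\end{cor}

\begin{rmk}
The closest earlier result is Theorem 1.4 of Angenent \cite{An3}. As a special case, it gives a simple closed geodesic meeting $\gamma$ exactly $2p$ times for every integer $p$ strictly between $1$ and the inverse rotation number of $\gamma$. Theorem \ref{chain} is a version of this with prescribed index and a length bound. The Morse theory of curves with a fixed intersection pattern was developed in \cite{An3} and by Alves and Mazzucchelli \cite{AM}. Applying a degree argument to a sphere of unstable directions with few zeros is an idea from scalar parabolic equations, due to Brunovsk\'y and Fiedler \cite{BF} and Angenent and Fiedler \cite{AF}.
\end{rmk}

A bumpy sphere may have infinitely many simple closed geodesics. Colding and Hingston \cite{CH} gave an open set of such metrics, and also a smooth metric with unbounded indices. Put $I(g)=\{k:c_k(g)=\infty\}$. The next theorem is the reason why Theorem \ref{main} needs no assumption on the total number of geodesics.

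\begin{thm}\label{infinite}
Suppose that a bumpy sphere $(S^2,g)$ has infinitely many simple closed geodesics. Then $I(g)$ is an interval of integers containing $\{2,3,4\}$, and all but finitely many simple closed geodesics have index in $I(g)$. Conversely, for every $n\ge4$ there is a bumpy metric with $I(g)=\{2,\dots,n\}$.
\end{thm}

When $I(g)\neq\emptyset$, we do not classify the type numbers that remain finite. For instance, we do not know whether $c_0(g)$ can then vanish.

The proofs rest on three observations. First, a sphere in the span of the first $2p+1$ unstable directions of $\gamma$ is homologically nontrivial among shorter curves meeting $\gamma$ at most $2p$ times. It must be cancelled by other geodesics, which accounts for the terms $t^{2p}+t^{2p+1}$ in \eqref{new}. Second, if $\gamma$ is long, a curve of bounded length which meets $\gamma$ a bounded number of times cannot contain two suitably chosen points. This gives lower bounds for the lengths of the geodesics we find. Third, a $C^1$-small change of the metric replaces one geodesic by the periodic solutions of a scalar ODE, without affecting the count of the others.

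Section 2 sets up the Morse theory, and Section 3 proves the statement about long geodesics. Section 4 proves Theorem \ref{chain} and Corollary \ref{general}. The first part of Theorem \ref{infinite} is proved in Section 5. Section 6 describes the perturbations of the metric, and Section 7 proves Theorem \ref{main}. The examples of Theorem \ref{infinite} are constructed in Section 8. The Appendix contains two compactness lemmas.

\section{Morse Theory for the Curve Shortening Flow}

In this section we prove Morse relations for open sets of curves which are invariant under the flow. The metric is bumpy in Sections 2--5, and homology has $\Z_2$ coefficients.

Let $\cS$ be the space of \emph{oriented} unparametrized smooth simple closed curves with the smooth topology, and let $\Gamma$ be the set of unoriented simple closed geodesics. A superscript $a$ denotes the subset of curves of length less than $a$. Each $\Gamma^a$ is finite by Lemma \ref{compact}. In Fermi coordinates along a simple closed geodesic of length $\ell$,
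\begin{equation}\label{fermi}
g=J^2dx^2+dy^2,\qquad J=1-\tfrac12K(x)y^2+O(y^3),\qquad x\in\R/\ell\Z,
\end{equation}
where $K$ is the Gaussian curvature along the geodesic. Its index and nullity are those of $-\partial_x^2-K$ on periodic functions.

We use the following known properties of the curve shortening flow.

\begin{thm}\label{flow}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Each curve in $\cS$ stays embedded, and it either shrinks to a point or converges in $C^1$ to a member of $\Gamma$.
\item The number of intersection points with a fixed $\gamma\in\Gamma$ does not increase.
\item For each small $\rho>0$, slowing down the flow on $\cS^\rho$ gives a continuous semiflow $\psi_\tau$ on $\cS$. It commutes with reversal of orientation, and it carries every shrinking curve into $\cS^\rho$.
\item Let $\ell>\rho$, and let $\cN$ be a $C^1$-neighborhood of the simple closed geodesics of length $\ell$. There is $\delta>0$ such that every compact subset of $\cS^{\ell+\delta}$ is mapped into $\cN\cup\cS^\ell$ by $\psi_\tau$ for all large $\tau$.
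\end{enumerate}
\end{thm}

Part (i) is due to Grayson \cite{Gr}, the limit being unique because each $\Gamma^a$ is finite. Part (ii) is due to Angenent \cite{An1,An2}. Parts (iii) and (iv) are Theorem 1.2 of \cite{DMMS}, combined with Lemma \ref{compact}.

For $A\subset\Gamma$, let $\cS_A$ consist of the curves which shrink to a point or converge to a member of $A$. We call $A$ \emph{admissible} if $\cS_A$ contains a $C^1$-neighborhood of each member of $A$. Then $\cS_A$ is open, since it is the union of the preimages under the flow of these neighborhoods and of $\cS^\rho$. Finite unions and intersections of admissible sets are admissible, and so are $\emptyset$, $\Gamma^a$ and $\Gamma$. For admissible $B\subset A$ we write
\[
H_k(A,B)=H_k(\cS_A,\cS_B),\qquad P(A,B)=\sum_k\dim H_k(A,B)\,t^k .
\]

For $\gamma\in\Gamma$ put
\[
\Gamma_m(\gamma)=\{\beta\in\Gamma\setminus\{\gamma\}:\#(\beta\cap\gamma)\le m\}.
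\]
Distinct geodesics are transverse. So by (ii), a curve which meets $\gamma$ in at most $m$ points lies in $\cS_{\Gamma_m(\gamma)\cup\{\gamma\}}$. It follows that the sets
\begin{equation}\label{adm}
\Gamma^a_m(\gamma)\ \text{ for } a\le|\gamma|,\qquad \Gamma_m(\gamma)\cup\Gamma_m(\gamma')\ \text{ for }\gamma'\in\Gamma_m(\gamma)
\end{equation}
are admissible.

If every orbit starting in a compact set enters an open forward invariant set, then all of them do so within a common time. The following variant will be used several times.

\begin{lem}\label{push}
Let $A$ be a finite union of sets $\Gamma_m^a(\gamma)$, and let $Z\subset\cS_A$ be compact. For large $\tau$, each $\alpha\in\psi_\tau(Z)$ either has length less than $\rho$, or satisfies $|\alpha|<a$ and $\#(\alpha\cap\gamma)\le m$ for one of the triples $(a,m,\gamma)$.
\end{lem}

\begin{proof}
Each alternative is preserved by the flow. Each orbit in $\cS_A$ enters an open set on which one of them holds. Now use the compactness of $Z$.
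\end{proof}

\begin{prop}\label{morse}
Let $B\subset A$ be admissible. If $A\setminus B$ contains no geodesic of index $k$, then $H_k(A,B)=0$. If $A\setminus B$ is finite, then
\[
2\sum_{\beta\in A\setminus B}t^{\ind(\beta)}=P(A,B)+(1+t)S(t)
\]
for a polynomial $S$ with nonnegative integer coefficients.
\end{prop}

\begin{proof}
Filter $A$ by the admissible sets $B\cup A^a$. Since chains have compact support, it suffices to treat the case where all members of $A\setminus B$ have the same length $\ell$. We show that $H_*(A,B)$ then has one generator of degree $\ind(\beta)$ for each $\beta\in A\setminus B$ and each orientation of $\beta$.

Let $\beta$ be an oriented simple closed geodesic of length $\ell$, with negative eigenspace $E$. Let $\cN_\beta$ consist of the graphs of $v+w$, where $v\in E$ and $w\perp E$ both have $C^1$-norm less than $r$. Denote the length of the graph by $\Lambda(v+w)$. As $r\to0$, the Hessian of $\Lambda$ converges to the index form as a quadratic form on $H^1$. Hence for small $r$ the function $\Lambda$ is strictly concave in $v$ and strictly convex in $w$. Thus $\Lambda(w)\ge\ell$, $\Lambda(v)<\ell$ for $v\ne0$, and
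\[
\Lambda(v+sw)\le\max\{\Lambda(v),\Lambda(v+w)\}\qquad(0\le s\le1).
\]
For any $\delta>0$, shrinking $w$ therefore retracts $(\cN_\beta^{\ell+\delta},\cN_\beta^\ell)$ onto $(D_\beta,D_\beta\setminus\{\beta\})$, where $D_\beta$ is the disk $\{w=0\}$.

Take $r$ so small that the sets $\cN_\beta$ are disjoint, their $C^1$-closures contain no other simple closed geodesics, and they lie in $\cS_A$ or $\cS_B$ whenever $\beta$ does. Take $\delta$ from Theorem \ref{flow}(iv). Put $X=\cS_A$ and $W=X^\ell\cup\bigcup_{\beta\in A}\cN_\beta^{\ell+\delta}$, the union being over oriented geodesics of length $\ell$.

Every compact subset of $X^{\ell+\delta}$ flows into $W$. Indeed, after some time each of its orbits stays in a single $\cN_\beta$ as long as its length is at least $\ell$. The orbits which at that time have length at least $\ell$ and lie in some $\cN_\beta$ with $\beta\notin A$ form a compact set. They do not converge to $\beta$, so they enter $X^\ell$ within a common time.

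By excision, the disks $D_\beta$ with $\beta\in A$ give a basis of $H_*(W,X^\ell)$. By the previous paragraph they span $H_*(X^{\ell+\delta},X^\ell)$. They are independent there as well: a chain giving a relation can be flowed into $W$, and meanwhile $D_\beta$ stays in $X^\ell\cup\{\beta\}\subset W$.

The same holds for $Y=\cS_B$, and $Y^\ell=X^\ell$. By the exact sequence of a triple, $H_*(X^{\ell+\delta},Y^{\ell+\delta})$ has the required basis. Finally, every orbit in $X$ enters the open forward invariant set $Y\cup X^{\ell+\delta}$. Together with excision, this gives $H_*(X,Y)\cong H_*(X^{\ell+\delta},Y^{\ell+\delta})$.
\end{proof}

The global topology is classical. We recall the argument for oriented curves.

\begin{lem}\label{top}
$P(\Gamma,\emptyset)=t+t^3$.
\end{lem}

\begin{proof}
Identify an oriented curve with the disk on its left. By Smale's theorem \cite{Sm},
\[
\cS=\mathrm{Emb}^+(D^2,S^2)/\mathrm{Diff}^+(D^2)\simeq SO(3)/SO(2)=S^2.
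\]
Write $\cS_\emptyset=\cS_+\sqcup\cS_-$, according as the left or the right disk shrinks. It suffices to show that $\cS_\pm\to\cS$ are weak homotopy equivalences.

Given a map $(D^k,\partial D^k)\to(\cS,\cS_+)$, flow until the curves over $\partial D^k$ are very short. Parametrize the left disks continuously by Riemann maps $f$, and deform the curves through $f(\{|z|=r\})$ as $r$ decreases to a small value. Over $\partial D^k$ the curves remain short, because $\int_{|z|=r}|f'|\,|dz|$ is increasing in $r$ in an isothermal chart. This compresses the map into $\cS_+$. The case of $\cS_-$ is symmetric.
\end{proof}

\section{Separated Points on a Long Geodesic}

In this section we show that a long simple closed geodesic obstructs curves of bounded length. We say that distinct points $x,x'\in S^2$ are \emph{$(a,m)$-separated by $\gamma$} if no $\alpha\in\cS^a$ with $\#(\alpha\cap\gamma)\le m$ contains both of them.

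\begin{lem}\label{far}
For all $a,m$ there is $L(a,m)\ge a$ with the following property. If $\gamma\in\Gamma$ and $|\gamma|>L(a,m)$, then every $x\in S^2$ is $(a,m)$-separated by $\gamma$ from infinitely many points of $\gamma$.
\end{lem}

\begin{proof}
Fix $r$ less than the convexity radius. Choose $\epsilon<r$ so small that, for every $p$, a geodesic chord of $B_r(p)$ which meets $B_\epsilon(p)$ divides $\partial B_r(p)$ into two arcs of angle greater than $2\pi/3$. Among three disjoint chords of this kind, one separates the other two, since otherwise they would cut off three disjoint arcs.

Cover $S^2$ by open balls $B_1,\dots,B_\nu$ of radius $\epsilon$. Call the components of $B_i\cap\gamma$ \emph{chords}, those of $B_i\setminus\gamma$ \emph{cells}, and both kinds \emph{pieces} of $B_i$. A chord borders two cells. By the choice of $\epsilon$, a cell borders at most two chords. Every piece is convex, because a minimizing segment crosses a chord at most once. Hence the intersection of a piece of $B_i$ with $B_j$ is connected, and so it lies in a single piece of $B_j$.

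Form a graph whose vertices are the pieces of all the balls. Join each chord to the cells it borders, and join pieces of different balls when they intersect. Every vertex has degree at most $\nu+1$.

Let $\alpha\in\cS^a$ contain $x$ and meet $\gamma$ in at most $m$ points. By the Lebesgue number lemma, $\alpha$ is a union of a bounded number of arcs, each contained in one ball. Along such an arc the piece changes at most $2m$ times. So every point of $\alpha$ lies in a piece within graph distance $C(a,m)$ of a fixed piece containing $x$. The number of these pieces is bounded independently of $\gamma$, and each chord has length at most $2\epsilon$. Thus the points of $\gamma$ which are not separated from $x$ lie in a set of bounded length.
\end{proof}

For $\alpha\in\cS$, let $d_\alpha(x)$ be the signed distance from $x$ to $\alpha$, positive on the left. It is continuous in $\alpha$ and changes sign with the orientation. If $x_1\neq x_2$ and $\rho$ is small compared with their distance, then
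\begin{equation}\label{small}
d_\alpha(x_1)+d_\alpha(x_2)\ne0\qquad\text{for all }\alpha\in\cS^\rho .
\end{equation}
Indeed, if the sum vanished, one of the points would lie in the small closed disk bounded by $\alpha$, and both would be within $\rho$ of $\alpha$. The sets $\cS_A$ do not depend on $\rho$. So whenever finitely many points have been chosen, we take $\rho$ small enough for \eqref{small} to hold for each pair of them.

\section{Geodesics of Smaller Index}

In this section we prove Theorem \ref{chain}, together with a lower bound for the length of $\beta$.

Let $\gamma\in\Gamma$ have index $n$, and let $E_j$ be the span of the first $j$ eigenfunctions of $-\partial_x^2-K$ along $\gamma$. By Sturm's theorem, a nonzero element of $E_j$ has at most $2\lfloor j/2\rfloor$ zeros. (For eigenfunctions this is the oscillation theorem. For linear combinations it follows from \cite{An1}, applied to the linear heat flow started at time $-\infty$.)

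For $j\le n$, let $\Sigma_j$ be the $(j-1)$-sphere formed by the graphs of those $u\in E_j$ which have a fixed small $L^2$-norm. These curves are shorter than $\gamma$. Putting $A_p=\Gamma^{|\gamma|}_{2p}(\gamma)$, we have
\[
\Sigma_j\subset\cS_{A_{\lfloor j/2\rfloor}}.
\]

\begin{lem}\label{sphere}
Let $0\le a\le|\gamma|$, let $x_1,x_2\in\gamma$ be $(a,m)$-separated by $\gamma$, and put $B=\Gamma^a_m(\gamma)$. If $p\ge1$ and $2p+1\le n$, then
\[
[\Sigma_{2p+1}]\ne0\quad\text{in }H_{2p}(A_p\cup B,A_{p-1}\cup B).
\]
\end{lem}

\begin{proof}
Complete $x_1,x_2$ to distinct points $x_0,\dots,x_{2p}$ of $\gamma$, and define
\[
D:\cS\to\R^{2p+1},\qquad D(\alpha)=(d_\alpha(x_0),\dots,d_\alpha(x_{2p})).
\]
Let $U$ be the complement of the origin in $\R^{2p+1}$, and $V$ the complement of the zeroth coordinate axis. Since $V\simeq S^{2p-1}$, we have $H_{2p}(V)=0$.

By Sturm's theorem, $u\mapsto(u(x_0),\dots,u(x_{2p}))$ is an isomorphism $E_{2p+1}\to\R^{2p+1}$. Up to one overall sign, its components have the same signs as those of $D$ on the graph of $u$. Hence $D(\Sigma_{2p+1})$ generates $H_{2p}(U)$. By Theorem \ref{flow}(ii), so does $D(\psi_\tau\Sigma_{2p+1})$ for every $\tau$.

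Suppose that $\Sigma_{2p+1}=\partial w+z$, where $w$ is a chain in $\cS_{A_p\cup B}$ and $z$ is a cycle in $\cS_{A_{p-1}\cup B}$. Apply Lemma \ref{push} with $\tau$ large. A curve of $\psi_\tau w$ either meets $\gamma$ at most $2p$ times or misses one of $x_1,x_2$. So $D(\psi_\tau w)\subset U$. A curve of $\psi_\tau z$ either meets $\gamma$ at most $2p-2$ times or misses one of $x_1,x_2$. So $D(\psi_\tau z)\subset V$. Therefore $D(\psi_\tau\Sigma_{2p+1})$ is homologous in $U$ to a cycle in $V$, which is a contradiction.
\end{proof}

\begin{prop}\label{descent}
Let $2\le k<n$, $m=2\lceil k/2\rceil$ and $0\le a\le|\gamma|$. Suppose that two points of $\gamma$ are $(a,m)$-separated by $\gamma$. Then there is $\beta\in\Gamma$ with
\[
\ind(\beta)=k,\qquad a\le|\beta|<|\gamma|,\qquad\#(\beta\cap\gamma)=m .
\]
\end{prop}

\begin{proof}
Let $B=\Gamma^a_m(\gamma)$. We claim that $H_k(A_{m/2}\cup B,A_{m/2-1}\cup B)\ne0$. For even $k$ this is Lemma \ref{sphere}. For $k=2p+1$, the lemma shows that $\Sigma_{2p+1}$ is nonzero in $H_{2p}(\cS_{A_p\cup B})$. It bounds a hemisphere of $\Sigma_{2p+2}\subset\cS_{A_{p+1}}$, and the claim follows.

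Proposition \ref{morse} now gives $\beta\in A_{m/2}\setminus(A_{m/2-1}\cup B)$ of index $k$. Two transverse closed curves on $S^2$ meet an even number of times, so $\#(\beta\cap\gamma)=m$. Since $\beta\notin B$, we have $|\beta|\ge a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chain}]
For $k\ge2$, use Proposition \ref{descent} with $a=0$. Any two distinct points are $(0,m)$-separated.

For $k=1$, pick distinct $x_1,x_2\in\gamma$. The function $d_\alpha(x_1)+d_\alpha(x_2)$ vanishes neither on $\cS^\rho$ nor on curves disjoint from $\gamma$. It has opposite signs on the orbits of the two curves of $\Sigma_1$. By Lemma \ref{push}, these two curves cannot be joined in $\cS_{A_0}$. They are joined in $\Sigma_2\subset\cS_{A_1}$. Hence $H_1(A_1,A_0)\ne0$, and Proposition \ref{morse} gives $\beta$.

The last assertion follows by applying the case $k=n-1$ repeatedly.
\end{proof}

\begin{proof}[Proof of Corollary \ref{general}]
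Adding $\eta y^2$, cut off away from $\gamma$, to $J$ in \eqref{fermi} lowers the curvature along $\gamma$ by $2\eta$. For small $\eta>0$ this makes $\gamma$ nondegenerate of index $n$. So there are bumpy metrics $g_i\to g$ in $C^\infty$ with simple closed geodesics of index $n$ converging to $\gamma$. Let $\beta_i$ be given by Theorem \ref{chain}. By Lemma \ref{compact}, a subsequence converges to a simple closed geodesic $\beta$ with $|\beta|\le|\gamma|$. The eigenvalues converge, so $\ind(\beta)\le k\le\ind(\beta)+\nul(\beta)$. In particular $\beta\neq\gamma$. Thus $\beta$ is transverse to $\gamma$, and the number of intersections passes to the limit.
\end{proof}

\section{Spheres with Infinitely Many Simple Closed Geodesics}

In this section we prove the first part of Theorem \ref{infinite}. The main point is to produce geodesics of index $4$. They arise from a homology between a sweepout of bounded length and a sweepout adapted to a long geodesic.

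Given $\gamma\in\Gamma$, choose a diffeomorphism $f$ from the unit sphere to $S^2$ which takes the equator to $\gamma$. For a unit vector $v$ and $|s|<1$, let $\Phi(v,s)$ be the oriented boundary of $f(\{y:y\cdot v>s\})$. Each of these curves equals $\gamma$ or meets it in at most two points. The involution $(v,s)\mapsto(-v,-s)$ reverses orientation. Once $\rho$ is fixed, we restrict $\Phi$ to $X=S^2\times[-s_0,s_0]$, where $|\Phi(v,s)|<\rho$ for $|s|\ge s_0$.

To place $\Phi$ in one of the admissible sets \eqref{adm}, we need a second long geodesic.

\begin{lem}\label{partner}
If $|\gamma|>L(b,2)$, then $\Gamma_2(\gamma)$ contains a geodesic of length at least $b$.
\end{lem}

\begin{proof}
Otherwise $B=\Gamma_2(\gamma)=\Gamma_2^b(\gamma)$ is admissible. Choose points $x_1,x_2$ which are $(b,2)$-separated by $\gamma$, and a point $x_0\notin\gamma$.

The set $Z=X\setminus\Phi^{-1}(\cS_B)$ is compact, and every curve of $\Phi(Z)$ converges to $\gamma$. By Dini's theorem and Theorem \ref{flow}(iv), there is a time $\tau_0$ at which all these curves are so close to $\gamma$ that they miss $x_0$. Define $F_0(\xi)=d_{\psi_{\tau_0}\Phi(\xi)}(x_0)$ for $\xi\in X$. Then $\Phi$ maps the compact set $F_0^{-1}(0)$ into $\cS_B$. By Lemma \ref{push}, for large $\tau$ the functions
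\[
F_j(\xi)=d_{\psi_\tau\Phi(\xi)}(x_j),\qquad j=1,2,
\]
have no common zero on this set. Thus $F=(F_0,F_1,F_2)$ is an odd map $X\to\R^3\setminus\{0\}$. By \eqref{small}, it sends each boundary sphere of $X$ into an open half-space. It therefore extends to an odd map $S^3\to\R^3\setminus\{0\}$, contrary to the Borsuk--Ulam theorem.
\end{proof}

\begin{prop}\label{four}
If $\Gamma$ is infinite, then $c_4(g)=\infty$.
\end{prop}

\begin{proof}
Suppose that $c_4(g)<\infty$. Choose $a$ so that $\Gamma^a$ contains all geodesics of index $4$, and so that the generator $\omega$ of $H_3(\Gamma,\emptyset)=\Z_2$ comes from $H_3(\Gamma^a,\emptyset)$. Since the lengths in $\Gamma$ are unbounded, Lemma \ref{partner} gives $\gamma\in\Gamma$ and $\gamma'\in\Gamma_2(\gamma)$, both longer than $L(a,2)$. By Lemma \ref{far}, there are distinct points $x_1,x_2,x_3$ such that $x_1,x_2$ are $(a,2)$-separated by $\gamma$, and $x_1,x_3$ are $(a,2)$-separated by $\gamma'$. The set $A=\Gamma_2(\gamma)\cup\Gamma_2(\gamma')$ is admissible, and $\Phi(X)\subset\cS_A$.

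We first show that these three points detect $\omega$. The flow identifies $H_3(\Gamma,\emptyset)$ with $H_3(\cS,\cS^\rho)$. Let $D(\alpha)=(d_\alpha(x_j))_{j=1,2,3}$. Its zero set is the disjoint union of two closed sets $\mathcal C$ and $\mathcal C'$, according to the cyclic order of the three points along $\alpha$. With $\mathcal W=\cS\setminus\mathcal C'$, consider
\[
e:H_3(\cS,\cS^\rho)\to H_3(\cS,\cS\setminus\mathcal C)\cong H_3(\mathcal W,\mathcal W\setminus\mathcal C)\xrightarrow{D_*}H_3(\R^3,\R^3\setminus\{0\})=\Z_2 .
\]
Three points determine a round circle, so exactly one parameter is mapped into $\mathcal C$ by $\Phi$. The components of $D\circ\Phi$ have the same signs as those of $(f^{-1}(x_j)\cdot v-s)_j$, and the latter map is a local diffeomorphism at that parameter. Hence $e[\Phi]=1$. It follows that $[\Phi]=\omega$, and that every relative cycle representing $\omega$ contains a curve through $x_1,x_2,x_3$.

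Now $H_4(\Gamma,A\cup\Gamma^a)=0$ by Proposition \ref{morse}, so $H_3(A\cup\Gamma^a,\emptyset)\to H_3(\Gamma,\emptyset)$ is injective. Thus $[\Phi]\in H_3(A,\emptyset)$ and a preimage of $\omega$ in $H_3(\Gamma^a,\emptyset)$ agree in $H_3(A\cup\Gamma^a,\emptyset)$. By the Mayer--Vietoris sequence, $\omega$ comes from $H_3(A^a,\emptyset)$. But $A^a=\Gamma_2^a(\gamma)\cup\Gamma_2^a(\gamma')$. So by Lemma \ref{push}, $\omega$ has a representative in which no curve contains all of $x_1,x_2,x_3$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{infinite}]
Let $k\ge2$, and suppose that infinitely many members of $\Gamma$ have index greater than $k$. Their lengths are unbounded. By Lemma \ref{far} and Proposition \ref{descent}, there are then arbitrarily long geodesics of index $k$. Thus
\begin{equation}\label{down}
k\ge2\ \text{ and }\ \sum_{j>k}c_j(g)=\infty\quad\Longrightarrow\quad c_k(g)=\infty .
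\end{equation}

Next suppose that $c_1(g)<\infty$. For large $a$ we have $H_1(\Gamma,\Gamma^a)=0$, so $H_0(\Gamma^a,\emptyset)=0$ by Lemma \ref{top}. By Proposition \ref{morse}, $\Gamma^a$ then contains at most $c_1(g)$ geodesics of index $0$. Hence $0\in I(g)$ implies $1\in I(g)$. The assertions follow from this, \eqref{down} and Proposition \ref{four}.
\end{proof}

\section{Perturbation of the Metric}

In this section we create simple closed geodesics of prescribed index without changing the count of the others. Fix an open $C^1$-neighborhood $\mathcal O$ of the round metric as in Lemma \ref{round}. It may be taken arbitrarily small. Let $\mathcal G$ be the set of smooth metrics in $\mathcal O$ whose simple closed geodesics are all nondegenerate. For $g\in\mathcal G$ there are finitely many of them, so $M_g$ is a polynomial.

\subsection{Reduction to a scalar equation}
Let $g\in\mathcal G$, and let $\gamma$ be a simple closed geodesic with $\ell$, $J$, $K$ as in \eqref{fermi}. Let $f(x,u)$ be smooth on $\R/\ell\Z\times\R$, with $f=K(x)u$ for $|u|\ge1$. Consider the $\ell$-periodic solutions of
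\begin{equation}\label{ode}
u''+f(x,u)=0 .
\end{equation}
The index and nondegeneracy of a solution refer to $-\partial_x^2-f_u(x,u(x))$. The set of solutions is compact, since $f-Ku$ is bounded and $\partial_x^2+K$ is invertible.

\begin{lem}\label{surgery}
If all periodic solutions of \eqref{ode} are nondegenerate, then there is $g'\in\mathcal G$ with
\[
M_{g'}(t)=M_g(t)-t^{\ind(\gamma)}+\sum_ut^{\ind(u)} .
\]
If $g$ has positive curvature and $f_u>0$, then $g'$ has positive curvature. If $f(x,0)=0$, then $\gamma$ is a geodesic of $g'$ with the same arclength parameter, and the curvature along it is $f_u(x,0)$.
\end{lem}

\begin{proof}
Put $w(x,u)=\int_0^u(K(x)s-f(x,s))\,ds$. This function and all its derivatives are bounded. Let $\zeta(y)$ be a cutoff supported in the Fermi chart and equal to $1$ near $0$. Define
\[
g_\epsilon=J_\epsilon^2dx^2+dy^2,\qquad J_\epsilon=J+\epsilon^2\zeta(y)\,w(x,y/\epsilon).
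\]
Then $g_\epsilon\to g$ in $C^1$, and smoothly away from $\gamma$. The curvature $-\partial_y^2J_\epsilon/J_\epsilon$ satisfies
\begin{equation}\label{curv}
K_{g_\epsilon}=f_u(x,y/\epsilon)+O(\epsilon)\ \text{ for }|y|\le\epsilon,\qquad K_{g_\epsilon}=K_g+O(\epsilon^2)\ \text{ elsewhere}.
\end{equation}
We take $g'=g_\epsilon$ with $\epsilon$ small. The last two assertions follow from these formulas. By Lemmas \ref{round} and \ref{compact}, every simple closed $g_\epsilon$-geodesic is $C^1$-close to a simple closed $g$-geodesic $\beta$. We count those near each $\beta$.

\emph{Case 1: $\beta\ne\gamma$.} Here $\beta$ is transverse to $\gamma$. So geodesic arcs which follow $\beta$ once spend time $O(\epsilon)$ in $\{|y|\le\epsilon\}$. By \eqref{curv}, the coefficients of their Jacobi equations converge in $L^1$, uniformly in the initial vector. Hence the return maps of $g_\epsilon$, taken at a point of $\beta\setminus\gamma$, converge in $C^1$ to that of $g$. Since $\beta$ is nondegenerate, exactly one simple closed $g_\epsilon$-geodesic lies near it. Eigenvalues are continuous under $L^1$-convergence of the potential, so this geodesic is nondegenerate and has the same index as $\beta$.

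\emph{Case 2: $\beta=\gamma$.} The geodesics in question are the $C^1$-small periodic solutions of
\[
y''=J_\epsilon\,\partial_yJ_\epsilon+\frac{\partial_xJ_\epsilon}{J_\epsilon}\,y'+2\frac{\partial_yJ_\epsilon}{J_\epsilon}\,y'^2 .
\]
Here $\partial_yJ_\epsilon=-Ky+O(y^2+\epsilon)$ and $\partial_xJ_\epsilon=O(y^2+\epsilon^2)$. If $\|y\|_{C^1}/\epsilon\to\infty$ along a sequence $\epsilon\to0$, then $y/\|y\|_{C^1}$ would subconverge to a nonzero periodic Jacobi field of $\gamma$. So $u=y/\epsilon$ is bounded in $C^1$. The equation for $u$ extends smoothly to $\epsilon=0$, where it becomes \eqref{ode}. By compactness and the implicit function theorem, these geodesics correspond bijectively to the solutions of \eqref{ode}. By \eqref{curv}, the correspondence preserves nondegeneracy and index.
\end{proof}

\subsection{Changing the curvature along a geodesic}
Let $\tilde K>0$ be a periodic function. By Sturm--Liouville theory, the periodic eigenvalues of $-u''=\mu\tilde Ku$ satisfy
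\begin{equation}\label{weights}
0=\mu_1<\mu_2\le\mu_3<\mu_4\le\mu_5<\cdots .
\end{equation}
The operator $-\partial_x^2-\mu\tilde K$ has index $\#\{j:\mu_j<\mu\}$ and nullity $\#\{j:\mu_j=\mu\}$.

\begin{lem}\label{change}
Let $g\in\mathcal G$ have positive curvature, and let $\gamma$ have odd index $k$. Let $K_1>0$ be a smooth function on $\R/\ell\Z$ such that $-\partial_x^2-K_1$ is invertible of index $k$. Then there is a positively curved $g'\in\mathcal G$ with $M_{g'}=M_g$, for which $\gamma$ is a geodesic of length $\ell$ along which the curvature is $K_1$.
\end{lem}

\begin{proof}
Let $\mu_j(s)$ be the numbers \eqref{weights} for $\tilde K_s=(1-s)K+sK_1$, $0\le s\le1$. Since $k$ is odd, there is a smooth function $\mu(s)\in(\mu_k(s),\mu_{k+1}(s))$ with $\mu(0)=\mu(1)=1$. Then $K_s=\mu(s)\tilde K_s$ joins $K$ to $K_1$ through positive functions for which $\partial_x^2+K_s$ is invertible.

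Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For small $\eta>0$ put
\[
f(x,u)=K_{s(u)}(x)\,u,\qquad s(u)=\chi(-\eta\log|u|).
\]
Then $f=K_1u$ near $u=0$, and $f_u=K_{s(u)}+O(\eta)>0$. By Lemma \ref{surgery}, it remains to show that $0$ is the only periodic solution of \eqref{ode}.

Suppose there are nonzero solutions $u$ for a sequence $\eta\to0$. Let $r=\|u\|_{C^1}$ and $v=u/r$. We have $|s(u)-s(r)|\le C\eta\,\big|\log|v|\big|$, and $v\log|v|$ is bounded. Therefore $v''+K_{s(r)}v=O(\eta)$. Passing to a subsequence, we obtain a nonzero element in the kernel of some $\partial_x^2+K_s$, which is impossible.
\end{proof}

\subsection{Three bifurcations}

\begin{prop}\label{moves}
Let $g\in\mathcal G$ have positive curvature and a simple closed geodesic $\gamma$ of odd index $k$. There is $g'\in\mathcal G$ such that $M_{g'}-M_g$ is any prescribed one of the following:
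\begin{enumerate}[label=(\roman*)]
\item $t^k+t^{k+1}$;
\item $t^{k+1}+t^{k+2}$;
\item $q(1+t)$ for an integer $q\ge0$, provided that $k=1$.
\end{enumerate}
In cases (i) and (ii), $g'$ has positive curvature.
\end{prop}

\begin{proof}
Let $-\partial_x^2-K_*$ have index $k_*$ and kernel $E\neq0$. Let $V(x,u)$ be smooth with $V_u=u$ for $|u|\ge1$, and suppose that
\[
\bar V(v)=\int_0^\ell V(x,v(x))\,dx
\]
is a Morse function on $E$. For small $\delta\ne0$, consider \eqref{ode} with $f=K_*u-\delta V_u$. Write $u=v+w$ with $v\in E$ and $w\perp E$, and let $\Pi$ be the orthogonal projection onto $E$. The equation becomes
\[
\Pi\,V_u(x,u)=0,\qquad w''+K_*w=\delta(1-\Pi)V_u(x,u).
\]
Since $V_u-u$ is bounded, the first equation bounds $v$, and the second then gives $w=O(\delta)$. By the implicit function theorem, the solutions correspond bijectively to the critical points of $\bar V$. The small eigenvalues of $-\partial_x^2-K_*+\delta V_{uu}$ are $\delta$ times the eigenvalues of the Hessian of $\bar V$, up to $o(\delta)$. So each solution is nondegenerate, and its index is $k_*$ plus the index of the corresponding critical point of $\delta\bar V$.

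In each case below, $K_1=K_*-\delta$ is positive and $-\partial_x^2-K_1$ is invertible of index $k$. We first use Lemma \ref{change} to make $K_1$ the curvature along $\gamma$, and then apply Lemma \ref{surgery} to $f$. If $K_*>0$, then $f_u>0$ for small $\delta$.

Write $k=2p-1$ and $\omega=2\pi p/\ell$. Let $V_0'(u)=u\phi(u)$, where $\phi$ is smooth and even, $\phi(0)<0$, $\phi'>0$ on $(0,1)$, and $\phi=1$ on $[1,\infty)$. For $v\in E\setminus\{0\}$ and $r>0$,
\[
\frac{d}{dr}\bar V_0(rv)=r\int_0^\ell v^2\phi(rv)\,dx .
\]
The integral is nondecreasing in $r$ and passes from negative to positive values at a simple zero. So $\bar V_0$ has a nondegenerate maximum at $0$. On each ray it has exactly one other critical point, a nondegenerate minimum.

(i) For $\tilde K=1+\eta\cos2\omega x$ with small $\eta>0$, first-order perturbation theory gives $\mu_{2p}<\mu_{2p+1}$ in \eqref{weights}. Take $K_*=\mu_{2p}\tilde K$, $V=V_0$ and $\delta>0$. Then $k_*=k$ and $\dim E=1$. Thus $t^k$ is replaced by $2t^k+t^{k+1}$.

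(ii) Take $K_*=\omega^2$ and $\delta>0$. Then $k_*=k$ and $E=\{r\cos(\omega x-\theta)\}$. The function $\bar V_0$ is independent of $\theta$, so it has a nondegenerate circle of minima. Let
\[
V=V_0(u)+\eta\cos(\omega x)\,b(u),
\]
where $b$ is smooth, odd, supported in $[-1,1]$ and positive on $(0,1)$. On the circle of minima, the second term contributes a positive multiple of $\eta\cos\theta$ to $\bar V$. So for small $\eta>0$, $\bar V$ is Morse with exactly three critical points, of indices $0,1,2$. Thus $t^k$ is replaced by $t^k+t^{k+1}+t^{k+2}$.

(iii) Take $K_*=0$ and $\delta<0$. Then $k_*=0$ and $E$ consists of the constants. Let $V=V(u)$ have $q+1$ minima and $q$ maxima, all nondegenerate, and no other critical points. Then $t$ is replaced by $q+(q+1)t$.
\end{proof}

\section{Proof of Theorem \ref{main}}

In this section we combine the obstruction of Section 4 with the constructions of Section 6.

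\begin{proof}[Necessity]
Let $g$ be bumpy with all type numbers finite. By Proposition \ref{four}, $\Gamma$ is finite. Let $n$ be the largest index. By Proposition \ref{morse} and Lemma \ref{top},
\begin{equation}\label{oriented}
2M_g(t)=t+t^3+(1+t)S(t),
\end{equation}
where $S=\sum s_kt^k$ has nonnegative integer coefficients. In particular $n\ge3$. Let $N$ be the largest odd integer not exceeding $n$. Since $t+t^3\equiv(1+t)(t+t^2)$ modulo $2$, the coefficients $s_1,s_2$ are odd and all the others are even.

Let $p\ge2$ and $2p+1\le N$. Apply Lemma \ref{sphere}, with $a=0$, to a geodesic of index $n$. It shows that $H_{2p}(A_p,\emptyset)\ne0$, whereas $H_{2p}(\Gamma,\emptyset)=0$. The exact sequence of the triple gives
\[
P(A_p,\emptyset)+P(\Gamma,A_p)=t+t^3+(1+t)\sum_kr_kt^k,
\]
where $r_k$ is the dimension of the kernel of $H_k(A_p,\emptyset)\to H_k(\Gamma,\emptyset)$. So $r_{2p}\ge1$. Add the relations of Proposition \ref{morse} for $(A_p,\emptyset)$ and $(\Gamma,A_p)$, and compare with \eqref{oriented}. This gives $s_{2p}\ge r_{2p}\ge1$, and hence $s_{2p}\ge2$ by parity. Therefore
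\[
S(t)=t+t^2+2\sum_{p=2}^{(N-1)/2}t^{2p}+2Q(t),
\]
where $Q$ has nonnegative integer coefficients. Substituting in \eqref{oriented} gives \eqref{new}, and $\deg Q\le n-1\le N$.

If the curvature is positive, simple closed geodesics have length at most $2\pi/\sqrt{\min K}$ by Toponogov \cite{T}. So $\Gamma$ is finite and the above applies. Constant normal variations decrease length, so $Q(0)=c_0(g)=0$.
\end{proof}

\begin{proof}[Sufficiency]
An ellipsoid whose semi-axes are distinct and close to $1$ has exactly three simple closed geodesics. They are nondegenerate, of indices $1,2,3$ (Morse \cite[Chapter IX]{M}). This gives a positively curved metric in $\mathcal G$ with $M_g=t+t^2+t^3$.

Apply Proposition \ref{moves}(ii) with $k=3,5,\dots,N-2$ in turn, to reach $t+\dots+t^N$. Now every odd index up to $N$ occurs, and further moves do not decrease any type number. We can add $(1+t)t^j$ any number of times, by (i) for odd $j\le N$ and by (ii) for even $j$ with $2\le j\le N-1$. The curvature stays positive. If $Q(0)>0$, we finish with (iii) for $q=Q(0)$. The resulting metric lies in $\mathcal G$ and satisfies \eqref{new}.

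Finally, take a bumpy metric $C^\infty$-close to it. By Lemmas \ref{round} and \ref{compact} and the implicit function theorem, it has the same type numbers.
\end{proof}

\section{Examples with Infinitely Many Geodesics}

In this section we complete the proof of Theorem \ref{infinite} by constructing a bumpy metric with $I(g)=\{2,\dots,n\}$, for a given $n\ge4$. We join two spheres by a thin neck. Twisting curves around a neck also underlies the examples of \cite{CH}.

\subsection{The two halves}
Let $h=ds^2+R(s)^2d\theta^2$ be a smooth sphere of revolution with poles $o=\{s=0\}$ and $o'$. Assume that $R=\sinh s$ near $0$, and that $R$ has a single critical point, which is nondegenerate. The curvature is positive on the equator. On any other geodesic, rotation induces a nonzero Jacobi field with infinitely many zeros. So by compactness there is $T$ such that every geodesic arc of length $T$ has a pair of conjugate points in its interior.

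A meridian, viewed as a loop at $o$, has Dirichlet eigenvalues $\lambda_1<\lambda_2=0<\lambda_3$. Fix $r$ so small that $R=\sinh s$ on $[0,2r]$, and that the interior of the \emph{cap} $\{s\ge r\}$ contains a pair of conjugate points of this loop.

We say that a metric is \emph{near $h$} if it is sufficiently $C^1$-close to $h$, its curvature is bounded by a constant fixed in advance, and its curvature is at least $K_h$ minus a sufficiently small constant. Such metrics have the following property.

\smallskip
$(*)$ \emph{Two geodesic arcs meet if both are sufficiently $C^1$-close to an $h$-geodesic arc with a pair of conjugate points in its interior.}
\smallskip

Indeed, use Fermi coordinates along the first arc and arclength along the second. Then $y''=(J_y/J)(1-y'^2)$. If $y$ had no zero, this would read $y''+qy=0$ with $q\ge K_h-o(1)$, contrary to Sturm comparison.

Write $c=\langle\dot\gamma,\partial_\theta\rangle$ for the angular momentum of a unit speed geodesic. A \emph{pass} is a maximal geodesic arc in the cap which enters it with $|c|\le c_0$. Fix $c_0>0$ small. For metrics near $h$ on the cap, passes are close to meridians, and $c$ changes by less than $c_0/10$ along a pass. Moreover:
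\begin{enumerate}[label=(\alph*)]
\item Any two passes meet. Otherwise, let $c_0\to0$ and let the metrics tend to $h$. Two disjoint passes would subconverge either to distinct meridians, which cross at $o'$, or to the same meridian, where $(*)$ applies.
\item Fix $r_1<r$ with $\sinh r_1<c_0/4$. For metrics near $h$ on $\{s\ge r_1/2\}$, simple closed geodesics contained in $\{s\ge r_1\}$ have bounded length. Indeed, a very long one has two disjoint subarcs of length $T$ with nearly equal initial vectors, contrary to $(*)$.
\end{enumerate}

Fix a meridian loop $\eta$ with Fermi coordinates \eqref{fermi}, and an integer $j\ge2$. Choose a bump function $\mu(x)\ge0$, supported inside the cap and away from $o'$, such that the Dirichlet eigenvalues of $-\partial_x^2-K-\mu$ satisfy $\lambda_j<0<\lambda_{j+1}$. This is possible by scaling $\mu$, because these eigenvalues are simple. For small $\sigma>0$, choose a smooth even function $b$ supported in $(-\sigma,\sigma)$ with
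\[
b(0)=0,\qquad b''(0)=1,\qquad -\sigma\le b''\le1,\qquad\|b\|_{C^1}\le\sigma .
\]
Let $h_j$ be obtained by replacing $J$ with $J-\mu(x)b(y)$. Its curvature is $K_h+\mu b''+O(\sigma)$, so $h_j$ is near $h$ for small $\sigma$. The loop $\eta$ is a nondegenerate geodesic loop of $h_j$, of Dirichlet index $j$. For small $\sigma$ we also have:
\begin{enumerate}[label=(\alph*),start=3]
\item Every $h_j$-geodesic loop at $o$ formed by a pass and two radial segments has $\lambda_{j+1}>0$.
\end{enumerate}
To see this, let $\sigma\to0$, so that such loops subconverge to a meridian. If the limit is $\eta$, the curvature along them is at most $K+\mu+o(1)$. Otherwise they miss the perturbation, and $\lambda_{j+1}\ge\lambda_3>0$.

\subsection{The neck}
Take $h_{n-2}$ and $h_2$, and use $-s$ as the coordinate on the second sphere. Join their caps by the neck $\mathcal T=\{|s|\le r\}$ with the metric
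\[
ds^2+R_\epsilon^2\,d\theta^2,\qquad R_\epsilon^2=\sinh^2s+\epsilon^2\chi(s).
\]
Here $\chi\ge0$ is supported in $(-r,r)$ and equals $1$ near $0$. Call the resulting metric $g_\epsilon$. Where $\chi=1$, its curvature is $-(\sinh^4s+\epsilon^2\cosh2s)/R_\epsilon^4$. So for small $\epsilon$ the neck is negatively curved with strictly convex boundary. We take $\epsilon$ small, and then a bumpy metric $g$ sufficiently $C^\infty$-close to $g_\epsilon$.

Each homotopy class of paths in $\mathcal T$ with fixed ends contains a unique geodesic. It minimizes length in its class and depends continuously on the ends. We call a geodesic arc in $\mathcal T$ \emph{crossing} if it joins the two boundary circles, and \emph{returning} if both ends are on the same circle.

A simple returning arc is homotopic to an arc of that circle. So it has bounded length, and $c$ is almost constant along it. For $g_\epsilon$, a geodesic entering $\mathcal T$ with $|c|\ge\frac54\epsilon$ returns within a bounded time, by Clairaut's relation. Hence for $g$,
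\begin{equation}\label{momentum}
|c|<\tfrac54\epsilon\quad\text{at both ends of every crossing arc.}
\end{equation}

\begin{lem}\label{upper}
All but finitely many simple closed geodesics of $g$ have index between $2$ and $n$.
\end{lem}

\begin{proof}
Only one simple closed geodesic lies in $\mathcal T$. By (b), only finitely many avoid $\{|s|<r_1\}$. Any other one, $\gamma$, contains an arc in $\mathcal T$ with $|c|<c_0/3$ at its ends, and this arc is followed by a pass. Whenever such a pass is followed by a returning arc, the next arc is again a pass in the same cap. By (a) it is the same pass. Then $\gamma$ consists of one pass and one returning arc, so it has bounded length.

Apart from finitely many exceptions, $\gamma$ therefore alternates between crossing arcs and passes. By (a) it has exactly one pass in each cap. Both passes contain conjugate points, so $\ind(\gamma)\ge2$.

For the upper bound, prolong each pass at both ends until it reaches $|s|=\epsilon$. The curvature is negative on the rest of $\gamma$. So it suffices to show that on the prolonged pass in the half $h_j$, the form $\int(u'^2-Ku^2)$ has index at most $j$, with no boundary condition on $u$.

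Suppose this fails for a sequence $\epsilon\to0$. By \eqref{momentum} and Clairaut's relation, $|\dot s|$ is bounded away from $0$ on the added segments, and the prolonged passes subconverge, together with their lengths, to a loop as in (c). The curvature is uniformly bounded above. On the two end intervals of length $\epsilon$ it is at most $-\epsilon^{-2}/100$. Thus if $\int(u'^2-Ku^2)\le0$ and $\|u\|_{L^2}=1$, then $\|u'\|_{L^2}\le C$, and the integral of $u^2$ over the end intervals is at most $C\epsilon^2$. Hence $|u|\le C\sqrt\epsilon$ at the endpoints.

An orthonormal basis of a negative subspace of dimension $j+1$ therefore subconverges, uniformly and weakly in $H^1$, to orthonormal functions vanishing at the ends of the loop. By lower semicontinuity the index form is nonpositive on their span. This contradicts (c).
\end{proof}

\begin{lem}\label{lower}
The metric $g$ has infinitely many simple closed geodesics of index at least $n$.
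\end{lem}

\begin{proof}
The passes of $h_j$ close to $\eta$ form a two-parameter family. Suppose that a variation in this family keeps both end values of $c$ equal to zero to first order. Its Jacobi field, extended along $\eta$, then vanishes at both ends of $\eta$, and so it is zero. Hence the two end values of $c$ are coordinates on this family. They range over a square $[-\delta,\delta]^2$ independent of $\epsilon$, and the same holds for $g$. These passes are simple, and we may assume that their ends lie near $\theta=0$ and $\theta=\pi$.

Fix $i\in\Z$. A point of $[-\delta,\delta]^4$ determines one pass in each cap. In the universal cover of $\mathcal T$, join the ends near $(r,0)$ and $(r,\pi)$ by geodesics to the ends near $(-r,2\pi i)$ and $(-r,\pi+2\pi i)$, respectively. We obtain a closed broken geodesic, which we orient. It is simple: the lifts of the two crossing arcs have their ends in the same order on both boundary lines, and two geodesics in the cover meet at most once.

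By \eqref{momentum}, the four end values of $c$ on the crossing arcs define a continuous map of $[-\delta,\delta]^4$ into itself. At a fixed point, which exists by Brouwer's theorem, there are no corners. So we obtain a simple closed geodesic for every $i$. These geodesics are distinct, because their crossing arcs wind differently.

As $\epsilon\to0$, their prolonged passes converge to the two loops $\eta$, uniformly in $i$. These loops have Dirichlet indices $n-2$ and $2$. Compactly supported test functions on them show that the index is at least $n$ for small $\epsilon$.
\end{proof}

Lemmas \ref{upper} and \ref{lower} give $n\in I(g)\subset\{2,\dots,n\}$. By the first part of Theorem \ref{infinite}, $I(g)=\{2,\dots,n\}$. This completes the proof of that theorem.

\appendix
\section{Compactness of Simple Closed Geodesics}

We record two compactness statements which need only $C^1$-convergence of the metrics. The first is standard; compare \cite[Appendix A]{Ko}.

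\begin{lem}\label{compact}
Let $g_i\to g$ in $C^1$ be smooth metrics on $S^2$. Let $\alpha_i$ be simple closed curves of bounded length whose $g_i$-geodesic curvatures tend to $0$ uniformly. Then a subsequence converges in $C^1$, with multiplicity one, to a simple closed geodesic of $g$. In particular, if all simple closed geodesics of $g$ are nondegenerate, then only finitely many have length below a given bound.
\end{lem}

\begin{proof}
The curvature bound keeps the lengths away from $0$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^1$ to a closed geodesic. This geodesic has no transverse self-crossing, so it covers a simple closed geodesic $\gamma$. Then $\alpha_i$ is a multigraph over $\gamma$ in an annulus. Its sheets are ordered and it is connected, so it has only one sheet. The last statement holds because nondegenerate closed geodesics are isolated.
\end{proof}

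\begin{lem}\label{round}
There is a $C^1$-neighborhood $\mathcal O$ of the unit round metric such that every simple closed geodesic of a smooth metric in $\mathcal O$ has length less than $7$.
\end{lem}

\begin{proof}
Let $g_i$ converge to the round metric in $C^1$, and let $\gamma_i$ be simple closed $g_i$-geodesics. If unit tangent vectors of $\gamma_i$ converge, then the arcs of length $7$ starting from them converge in $C^1$ to a great circle. Pass to a subsequence for which this happens for one great circle. No further subsequence can produce a different great circle, because the two would cross transversally and $\gamma_i$ would not be simple. So all tangent lines of $\gamma_i$ approach those of a single great circle. As in Lemma \ref{compact}, $\gamma_i$ is then a one-sheeted graph over it, and $|\gamma_i|\to2\pi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} R. Abraham, \emph{Bumpy metrics}, Global Analysis, Proc. Sympos. Pure Math. XIV, Amer. Math. Soc., 1970, 1--3.

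\bibitem{AM} M. R. R. Alves and M. Mazzucchelli, \emph{From curve shortening to flat link stability and Birkhoff sections of geodesic flows}, arXiv:2408.11938.

\bibitem{An1} S. B. Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988), 79--96.

\bibitem{An2} S. B. Angenent, \emph{Parabolic equations for curves on surfaces II}, Ann. of Math. 133 (1991), 171--215.

\bibitem{An3} S. B. Angenent, \emph{Curve shortening and the topology of closed geodesics on surfaces}, Ann. of Math. 162 (2005), 1187--1241.

\bibitem{AF} S. B. Angenent and B. Fiedler, \emph{The dynamics of rotating waves in scalar reaction diffusion equations}, Trans. Amer. Math. Soc. 307 (1988), 545--568.

\bibitem{Ano} D. V. Anosov, \emph{On generic properties of closed geodesics}, Math. USSR Izv. 21 (1983), 1--29.

\bibitem{Ba} W. Ballmann, \emph{Der Satz von Lusternik und Schnirelmann}, Bonner Math. Schriften 102 (1978), 1--25.

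\bibitem{BF} P. Brunovsk\'y and B. Fiedler, \emph{Connecting orbits in scalar reaction diffusion equations}, Dynamics Reported 1 (1988), 57--89.

\bibitem{CH} T. H. Colding and N. Hingston, \emph{Metrics without Morse index bounds}, Duke Math. J. 119 (2003), 345--365.

\bibitem{DMMS} G. De Philippis, M. Marini, M. Mazzucchelli and S. Suhr, \emph{Closed geodesics on reversible Finsler 2-spheres}, J. Fixed Point Theory Appl. 24 (2022); arXiv:2002.00415.

\bibitem{Gr} M. A. Grayson, \emph{Shortening embedded curves}, Ann. of Math. 129 (1989), 71--111.

\bibitem{Ko} D. Ko, \emph{Morse index bound of simple closed geodesics on 2-spheres and strong Morse inequalities}, arXiv:2303.00644.

\bibitem{LS} L. Lusternik and L. Schnirelmann, \emph{Sur le probl\`eme de trois g\'eod\'esiques ferm\'ees sur les surfaces de genre 0}, C. R. Acad. Sci. Paris 189 (1929), 269--271.

\bibitem{MMN} F. C. Marques, R. Montezuma and A. Neves, \emph{Morse inequalities for the area functional}, J. Differential Geom. 124 (2023), 81--111.

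\bibitem{MN} F. C. Marques and A. Neves, \emph{Morse index of multiplicity one min-max minimal hypersurfaces and topology}, Adv. Math. 378 (2021), 107527.

\bibitem{M} M. Morse, \emph{The Calculus of Variations in the Large}, Amer. Math. Soc. Colloq. Publ. 18, 1934.

\bibitem{Sm} S. Smale, \emph{Diffeomorphisms of the 2-sphere}, Proc. Amer. Math. Soc. 10 (1959), 621--626.

\bibitem{T} V. A. Toponogov, \emph{Evaluation of the length of a closed geodesic on a convex surface}, Dokl. Akad. Nauk SSSR 124 (1959), 282--284.

\bibitem{Z} X. Zhou, \emph{On the multiplicity one conjecture in min-max theory}, Ann. of Math. 192 (2020), 767--820.

\end{thebibliography}

\end{document}
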